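\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\essinf}{\operatorname*{ess\,inf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic measure in codimension larger than one]
{The one-phase problem for harmonic measure in codimension larger than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n-1<s<n$. We prove that if the harmonic measure of an arbitrary domain in $\R^{n+1}$ is absolutely continuous with respect to $\HH^s$ on a set of finite $\HH^s$ measure, then on that set it is carried by countably many compact sets for which an explicit geometric energy is finite. The converse holds for sets of positive lower density. For $s$-AD regular boundaries, the associated square function characterizes the $A_\infty$ property, locates the absolutely continuous part of harmonic measure, and determines the dimension drop up to a constant factor.
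\end{abstract}

\maketitle

\section{Introduction}

A basic question about the harmonic measure $\omega$ of a domain $\Omega\subset\R^{n+1}$ is on which sets it can be absolutely continuous with respect to a Hausdorff measure $\HH^s$. For $s=n$ the answer to this one-phase problem is rectifiability. By \cite{AHM3TV}, if $\omega|_E\ll\HH^n|_E$ and $\HH^n(E)<\infty$, then $\omega|_E$ is $n$-rectifiable, and there is a matching quantitative theory \cite{AHMMT}. The purpose of this paper is to identify what replaces rectifiability when $n-1<s<n$. This is the whole range of codimension larger than one, since sets of finite $\HH^{n-1}$ measure are polar.

Most of the work in this range concerns $\dim\omega$, the least Hausdorff dimension of a set of full harmonic measure. Carleson \cite{Carleson}, Makarov and Volberg \cite{MV}, Volberg \cite{Volberg}, and Batakis \cite{Batakis} found many Cantor sets with the dimension drop $\dim\omega<\dim\partial\Omega$. Call a compact set $E$ $s$-AD regular, with constant $C_0$, if $C_0^{-1}r^s\le\HH^s(E\cap B(x,r))\le C_0r^s$ for $x\in E$ and $0<r\le\diam E$. Azzam \cite{Azzam} proved the dimension drop for all such sets with $s>n$, and for uniformly non-flat ones with $s$ close to $n$; see also \cite{CT}. Tolsa \cite{Tolsa} proved it for $s\in[n-\frac12,n)$ when $E$ lies in a $C^1$ hypersurface.

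In the opposite direction, David, Jeznach, and Julia \cite{DJJ} constructed planar AD regular sets of small dimension with $\omega\approx\HH^s|_E$. Recently Cai, Jeznach, and Tolsa \cite{CJT1}, \cite{CJT2} obtained such sets for every $s<1$, and inside a line for every $s<\frac12$. So absolute continuity does occur in fractional dimension, and one would like to know exactly when. No bi-Lipschitz invariant condition can decide this, because these examples are bi-Lipschitz equivalent to self-similar Cantor sets for which the dimension drops.

Throughout the paper $n\ge1$, $n-1<s<n$, and
$$\gamma=s-n+1\in(0,1).$$
Let $\EE$ be the fundamental solution of $-\Delta$ and let $U^\mu=\EE*\mu$. If $\mu$ has compact support and
\begin{equation}\label{growth}
\mu(B(x,r))\le C\,r^s\quad\mbox{for all balls,}
\end{equation}
then $U^\mu$ is $\gamma$-H\"older in $\R^{n+1}$, and its increments depend only on the masses of balls:
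$$U^\mu(x)-U^\mu(y)=c_n\int_0^\infty\big(\mu(B(x,r))-\mu(B(y,r))\big)\,\frac{dr}{r^n}.$$
For a measure $\tau$ and a function $u$, consider the Marcinkiewicz type integral
$$\MM_\tau u(x)=\int\frac{|u(x)-u(y)|^2}{|x-y|^{s+2\gamma}}\,d\tau(y).$$
We say that a compact set $F$ is \emph{balanced} if $\mu=\HH^s|_F$ satisfies \eqref{growth} and
$$\int\MM_\mu U^\mu\,d\mu<\infty.$$
The H\"older bound alone only shows that this energy diverges at most logarithmically. The situation is like that of Menger curvature, whose finiteness detects $1$-rectifiability \cite{Leger}. Our main result is the following.

\begin{theorem}\label{teo1}
\textup{(a)} Let $\Omega\subset\R^{n+1}$ be any domain with non-polar complement, and let $E\subset\partial\Omega$ be a Borel set with $\HH^s(E)<\infty$. If $\omega|_E\ll\HH^s|_E$, then there are balanced sets $F_1,F_2,\ldots\subset E$ such that $\omega(E\setminus\bigcup_iF_i)=0$.

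\textup{(b)} Let $F$ be balanced, with $\HH^s(F)>0$, and suppose that
\begin{equation}\label{lowdens}
\liminf_{r\to0}r^{-s}\,\HH^s(F\cap B(x,r))>0\quad\mbox{for $\HH^s$-a.e. $x\in F$.}
\end{equation}
Then for each $\ve>0$ there are a compact set $F'\subset F$ with $\HH^s(F\setminus F')<\ve$ and a domain with $s$-AD regular boundary containing $F'$, such that $\omega|_{F'}$ and $\HH^s|_{F'}$ are mutually absolutely continuous.
\end{theorem}

In particular, if $E$ has finite $\HH^s$ measure and positive lower density a.e., then $\HH^s|_E$ is singular to the harmonic measure of every domain if and only if $E$ has no balanced subset of positive measure. Part (a) requires no density or connectivity assumption. We make no claim about (b) without \eqref{lowdens}.

For AD regular sets there is a pointwise description, which also measures the dimension drop.

\begin{theorem}\label{teo2}
Let $E$ be $s$-AD regular, $\sigma=\HH^s|_E$, $\Omega=\R^{n+1}\setminus E$, and
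$$\MM(x,r)=\int_{|x-y|>r}\frac{|U^\sigma(x)-U^\sigma(y)|^2}{|x-y|^{s+2\gamma}}\,d\sigma(y),\qquad E_0=\{x\in E:\MM(x,0)<\infty\}.$$
Then $\omega$ and $\sigma$ are mutually absolutely continuous on $E_0$ and mutually singular on $E\setminus E_0$. For all $r$ small enough, depending on $x$,
\begin{align*}
\log\frac{\omega(B(x,r))}{r^s}&\approx\MM(x,r)\quad\mbox{for $\omega$-a.e. $x\in E\setminus E_0$,}\\
\log\frac{r^s}{\omega(B(x,r))}&\approx\MM(x,r)\quad\mbox{for $\sigma$-a.e. $x\in E\setminus E_0$.}
\end{align*}
Moreover, with the essential infimum taken with respect to $\omega$,
\begin{equation}\label{eqdim}
s-\dim\omega\approx\essinf_{x\in E}\ \limsup_{r\to0}\frac{\MM(x,r)}{\log(1/r)}.
\end{equation}
The implicit constants depend only on $n$, $s$, and $C_0$.
\end{theorem}

The next result shows that the part played in codimension one by the Riesz transform is taken here by the derivative of order $\gamma$, along $E$, of the single layer potential.

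\begin{theorem}\label{teo3}
In the setting of Theorem \ref{teo2}, the following are equivalent.
\begin{itemize}
\item[(a)] $\omega\in A_\infty(\sigma)$.
\item[(b)] $\int_{B(z,r)}\MM_{\sigma|_{B(z,r)}}U^\sigma\,d\sigma\le C\,r^s$ for all $z\in E$ and $r>0$.
\item[(c)] $\int\MM_\sigma U^{f\sigma}\,d\sigma\le C\int f^2\,d\sigma$ for all bounded Borel functions $f$.
\end{itemize}
\end{theorem}

As an illustration, we check the criterion for a class of sets which need not come from a dynamical system. Call $E$ a \emph{homogeneous Cantor set} if there is $C_1$ such that, for each $0<r\le\diam E$, $E$ splits into pieces which are translates of one another, have diameter at most $r$, and lie at mutual distances at least $r/C_1$. The pattern may change arbitrarily from scale to scale. Related planar sets were studied in \cite{Batakis}.

\begin{theorem}\label{teo4}
Let $E\subset\R^{n+1}$ be an $s$-AD regular homogeneous Cantor set. Then $\dim\omega<s$ for $\R^{n+1}\setminus E$, and $\HH^s|_E$ is singular to the harmonic measure of every domain.
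\end{theorem}

The starting point is the classical fact that harmonic measure with pole at infinity has constant potential. In \cite{DJJ}, \cite{CJT1}, \cite{CJT2} this is used to build examples. We need a form of it which is stable in the square summable sense, with no smallness assumption. Main Lemma \ref{main} provides this, by comparing the oscillations of $U^\sigma$ with the martingale differences of $\omega$ with respect to $\sigma$. In the harder direction one must exclude rapid growth of the density of $\omega$. Here we use the Alt--Caffarelli--Friedman formula, which applies precisely because $\gamma<1$.

The relation between martingale differences and $A_\infty$ is due to Fefferman, Kenig, and Pipher \cite{FKP} and Buckley \cite{Buckley}. Comparisons of the logarithm of the density with geometric square functions appear, in codimension one, in \cite{BJ} and \cite{AzzamTST}. For arbitrary domains we use the random grids of Nazarov, Treil, and Volberg \cite{NTV}.

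\section{Preliminaries}

Balls are closed. In Sections 2--4, $E$ is $s$-AD regular with $\diam E=1$, $\Omega=\R^{n+1}\setminus E$, $\sigma=\HH^s|_E$, and $U=U^\sigma$. The constants implicit in $\lesssim$ and $\approx$ depend on $n,s,C_0$.

\subsection{Harmonic measure}

The domain $\Omega$ is uniform and satisfies the capacity density condition; see \cite[Section 2]{Tolsa}. Let $\omega$ be the equilibrium probability measure of $E$. Then $G=c_E-U^\omega$ is continuous, positive in $\Omega$, and zero on $E$, for a suitable constant $c_E$. For each fixed pole $X$, the measure $\omega^X$ is comparable to $\omega$, so it suffices to prove Theorems \ref{teo2} and \ref{teo3} for $\omega$. For continuous $h$ we write $Hh(X)=\int h\,d\omega^X$ in $\Omega$, and $Hh=h$ on $E$.

We use the following standard facts \cite{Aikawa}, \cite{AH}, \cite{Ancona}, \cite{JK}. There are $\alpha\in(0,1)$ and $L>1$ such that, for $x\in E$ and $0<r\lesssim1$:
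\begin{itemize}
\item[(H1)] $\omega$ is doubling, and $\sup_{B(x,r)}G\approx r^{1-n}\omega(B(x,r))$.
\item[(H2)] If $v$ is harmonic in $\Omega\cap B(x,r)$ and vanishes continuously on $E\cap B(x,r)$, then $|v(X)|\lesssim(|X-x|/r)^\alpha\sup_{B(x,r)}|v|$ in $B(x,r)$. Also, $1-\omega^X(B(x,r))\lesssim(|X-x|/r)^\alpha$.
\item[(H3)] If $v,w$ are positive and harmonic in $\Omega\cap B(x,Lr)$ and vanish continuously on $E$ inside this ball, then $|\log\frac vw(X)-\log\frac vw(Y)|\lesssim(|X-Y|/r)^\alpha$ for $X,Y\in\Omega\cap B(x,r)$.
\end{itemize}

\begin{lemma}\label{lemdecay}
Let $x\in E$ and $0<r\le R\lesssim1$. Suppose that $|h|\le1$, $h=0$ on $E\setminus B(x,r)$, and $\int h\,d\omega=0$. Then
$$|Hh(X)|\lesssim\Big(\frac rR\Big)^\alpha\,\frac{\omega(B(x,r))}{\omega(B(x,R))}\quad\mbox{if }|X-x|\ge R.$$
\end{lemma}

\begin{proof}
We may assume $X\in\Omega$ and $r\ll R$. Let $g$ be the Green function with pole $X$. By (H3) there is $\kappa>0$ such that $g\approx\kappa G$ in $B(x,R/2L)$ and $|g-\kappa G|\le C\kappa(r/R)^\alpha G$ in $B(x,2r)$. A nonnegative continuous function which vanishes on $E$ and is harmonic elsewhere is subharmonic. Hence these inequalities pass to the Laplacians $\omega^X$ and $\omega$ in the interior of the balls. The first gives $\kappa\lesssim1/\omega(B(x,R))$, and the second then gives the lemma.
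\end{proof}

\subsection{Dyadic lattices}

By \cite{HK}, there are $\rho\in(0,\frac12)$ and boundedly many lattices $\DD^t=\bigcup_{j\ge0}\DD^t_j$ of nested Borel partitions of $E$ with the following properties, where $r_j=\rho^j$. Each $Q\in\DD_j^t$ has side $\ell(Q)=r_j$ and a center $z_Q\in Q$ with
\begin{equation}\label{fat}
E\cap B(z_Q,c\,r_j)\subset Q\subset B(z_Q,Cr_j),
\end{equation}
and each set $E\cap B(x,r)$ lies in a cube of side $\lesssim r$ from one of the lattices. We take $\DD_0^t=\{E\}$, and $Q_j^t(x)$ is the cube of $\DD_j^t$ containing $x$. Sums over $P\subset R$ run over $R$ and its descendants in the same lattice. The letter $q$ denotes a sufficiently large integer depending on $n,s,C_0$, possibly different at each occurrence. Negative indices are read as $0$.

Every cube $P$ has a descendant $q$ generations below at distance $\gtrsim\ell(P)$ from $E\setminus P$. Iterating this and using doubling, we get $\theta>0$ such that, for $\mu=\sigma$ and $\mu=\omega$,
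\begin{equation}\label{thin}
\mu\big(\{y\in P:\dist(y,E\setminus P)\le\lambda\,\ell(P)\}\big)\lesssim\lambda^\theta\mu(P),\qquad\lambda>0.
\end{equation}

Put $k_Q=\omega(Q)/\sigma(Q)$ and $U_Q=\fint_QU\,d\sigma$. For cubes of generation $j\ge1$, define
$$a(Q)=\ell(Q)^{-\gamma}\fint_Q|U-U_Q|\,d\sigma,\qquad b(Q)=\max_{Q'\text{ child of }Q}\Big|\frac{k_{Q'}}{k_Q}-1\Big|.$$
In generation $0$ it is convenient to set $a(E)=b(E)=1$. Let
$$a_j(x)^2=\sum_ta(Q_j^t(x))^2,\quad b_j(x)^2=\sum_tb(Q_j^t(x))^2,\quad\Theta_j(x)=\frac{\omega(B(x,r_j))}{r_j^s}.$$
Then $a_j,b_j\lesssim1$ and $\Theta_{j+1}(x)\approx\Theta_j(x)\approx k_{Q_j^t(x)}$. Since $U$ is $\gamma$-H\"older,
\begin{equation}\label{oscbig}
\osc_{E\cap B(x,r_j)}U\ge\eta\,r_j^\gamma\quad\Longrightarrow\quad a_{j-q}(x)\ge c(\eta)>0.
\end{equation}

Let $\{\mu,\nu\}=\{\sigma,\omega\}$ and $R\in\DD_i^t$. For $m\ge i$, the functions
$$X_m(y)=\frac{\nu(Q_m^t(y))}{\mu(Q_m^t(y))}\,\frac{\mu(R)}{\nu(R)}$$
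form a $\mu$-martingale on $R$ with mean $1$. Since $X_{m+1}/X_m\approx1$, and $u-1-\log u\approx(u-1)^2$ for $u\approx1$, we have
\begin{equation}\label{entropy}
\int_R(X_m-1-\log X_m)\,d\mu=-\int_R\log X_m\,d\mu\approx\sum_{P\subset R,\ \ell(P)>r_m}b(P)^2\mu(P).
\end{equation}
When $i=0$, the term $P=E$ must be omitted in the lower bound.

\subsection{The Main Lemma}

For $\mu\in\{\sigma,\omega\}$ let $A_i^\mu g(x)=\fint_{B(x,r_i)}g\,d\mu$. For a bounded sequence $f=(f_m)_{m\ge0}$ of nonnegative functions on $E$, set
$$(T_\ve^\mu f)_j=\sum_{i=0}^j\ \sum_{m\ge i}\rho^{\ve(j-i)}\rho^{\ve(m-i)}A_i^\mu f_m.$$
This is an almost diagonal operator in the spirit of \cite{FJ}. Since $A_i^\mu g\lesssim A_{i-1}^\mu g$, bounded shifts of the indices only affect constants. For $f=a^2$ or $f=b^2$, \eqref{fat} gives $f_j\lesssim A^\mu_{j-q}f_j\lesssim(T_\ve^\mu f)_j$.

We also have
\begin{equation}\label{compose}
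T_\ve^\mu T_{2\ve}^\mu f\lesssim_\ve T_\ve^\mu f.
\end{equation}
Indeed, by Fubini and doubling, $A_i^\mu A_{i'}^\mu f_{m'}\lesssim A^\mu_{I-1}f_{m'}$ with $I=\min(i,i')$. For a given intermediate index $m\ge\max(i,i')$, this term has weight
$$\rho^{\ve(j+m-2i)}\rho^{2\ve(m+m'-2i')}=\rho^{\ve(j+m'-2I)}\,\rho^{2\ve(m-\max(i,i'))}\,\rho^{\ve(m+m'-2i')}.$$
The product of the last two factors has bounded sum over $i,i',m$ when $I$ and $m'$ are fixed.

\begin{mlemma}\label{main}
There is $\ve\in(0,\gamma)$, depending only on $n,s,C_0$, such that at every point of $E$ and for every $j\ge0$,
$$(T_\ve^\sigma a^2)_j\approx(T_\ve^\omega a^2)_j\approx(T_\ve^\sigma b^2)_j\approx(T_\ve^\omega b^2)_j.$$
\end{mlemma}

\section{Proof of the Main Lemma}

\subsection{The potential in terms of harmonic measure}

\begin{lemma}\label{lemab}
For some $\ve_0>0$ we have $a_j^2\lesssim(T_{\ve_0}^\omega b^2)_j$.
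\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Let $j\ge1$ and $Q=Q_j^t(x)\subset B(x,Cr_j)$. For $0\le m\le j$ choose a cube $R_m$ of generation $m-q$ containing $E\cap B(x,(C+1)r_m)$, and put
$$d_m=\sum_{P\subset R_m}\Big(\frac{\ell(P)}{\ell(R_m)}\Big)^\gamma\,b(P)\,\frac{\omega(P)}{\omega(R_m)},\qquad D_m=\sum_{l=m}^jd_l.$$
Then $d_m\lesssim1$ and $d_0\ge1$. For every cube $R$ we have the weakly convergent expansion
\begin{equation}\label{haar}
(\omega-k_R\sigma)|_R=\sum_{P\subset R}\delta_P,\qquad\delta_P=\sum_{P'\text{ child of }P}(k_{P'}-k_P)\,\sigma|_{P'},
\end{equation}
where $\delta_P(P)=0$ and $\|\delta_P\|\lesssim b(P)\omega(P)$. So, if $\phi$ is Lipschitz and vanishes on $E\setminus R_m$,
\begin{equation}\label{lip}
\Big|\int\phi\,d(\omega-k_{R_m}\sigma)\Big|\lesssim\operatorname{Lip}(\phi)\,r_m^{s+1}\,k_{R_m}\,d_m.
\end{equation}
Applying this for $m$ and $m+1$ to the same bump function on $B(x,r_{m+1})$, we get $|k_{R_m}/k_{R_{m+1}}-1|\lesssim d_m+d_{m+1}$. Let $i$ be the largest $m\le j$ with $D_m\ge1$, so that $D_i\approx1$, and let $\kappa=k_{R_j}$. Then
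\begin{equation}\label{kk}
k_{R_m}\approx\kappa,\qquad|k_{R_m}/\kappa-1|\lesssim D_m\qquad(i\le m\le j).
\end{equation}

Let $\tau=\sigma-\omega/\kappa$. On $E$, the function $U^\tau$ differs from $U$ by a constant. Let $\psi$ be a smooth radial probability density supported in $B(0,1)$, and $\psi_m$ its dilate supported in $B(0,r_m)$. The kernel $K_m=\EE*(\psi_{m+1}-\psi_m)$ is supported in $B(0,r_m)$ and satisfies $|\nabla^lK_m|\lesssim r_m^{1-n-l}$ for $l\le2$. We write
$$U^\tau=\psi_i*U^\tau+\sum_{i\le m<j}K_m*\tau+\sum_{m\ge j}K_m*\tau.$$
Up to a constant, $U^\tau=U+G/\kappa$. By (H1) and \eqref{kk}, it follows that $|\nabla\psi_i*U^\tau|\lesssim r_i^{\gamma-1}\approx r_i^{\gamma-1}D_i$ in $B(x,Cr_j)$. In the same ball, \eqref{lip} and \eqref{kk} give $|\nabla K_m*\tau|\lesssim r_m^{\gamma-1}D_m$ for $i\le m<j$. Finally,
$$\|K_m*\delta_P\|_{L^1(\sigma)}\lesssim r_m^\gamma\min(1,\ell(P)/r_m)\,\|\delta_P\|,$$
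and so \eqref{haar} with $R=R_j$ yields
$$\sum_{m\ge j}\int_Q|K_m*\tau|\,d\sigma\lesssim\frac1\kappa\sum_{P\subset R_j}\ell(P)^\gamma\,b(P)\,\omega(P)\lesssim r_j^{s+\gamma}d_j.$$
Altogether,
$$a(Q)\lesssim\sum_{m=i}^j\rho^{(1-\gamma)(j-m)}D_m\lesssim\sum_{m=0}^j\rho^{(1-\gamma)(j-m)}d_m.$$
Since $d_m\lesssim\sum_{l\ge m-q}\rho^{\gamma(l-m)}A^\omega_{m-q}b_l(x)$, the lemma follows by Cauchy--Schwarz.
\end{proof}

\subsection{An auxiliary lemma}

We show next that the density of $\omega$ grows slowly through any range of scales in which $U$ is nearly constant on $E$.

\begin{lemma}\label{lemacf}
For each $\beta>0$ there are $\eta,C_\beta>0$ with the following property. If $x\in E$, $0\le i\le j$, and $\osc_{E\cap B(x,r_l)}U\le\eta\,r_l^\gamma$ for $i<l\le j$, then
$$\Theta_j(x)\le C_\beta\,\rho^{-\beta(j-i)}\,\Theta_i(x).$$
\end{lemma}

\begin{proof}
We claim that for every $N$ there are $K$ and $\eta$ such that, if $l\ge K$ and $\osc_{E\cap B(x,r_{l-K})}U\le\eta\,r_{l-K}^\gamma$, then $\Theta_{l+N}(x)\le C_2\Theta_l(x)$, with $C_2$ independent of $N$. The lemma follows by choosing $N$ with $C_2\le\rho^{-\beta N}$ and iterating, using doubling for the boundedly many remaining scales.

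Translate and rescale so that $B(x,r_l)$ is the unit ball, and let $u=U(0)-U$. Then $\Delta u=\sigma$ and $u$ is $\gamma$-H\"older with a uniform constant. Put $R=\rho^{-K}$ and $\delta=\eta R^\gamma$, so that $|u|\le\delta$ on $E\cap B(0,R)$. We will choose first $\delta$ and then $R$; this determines $\eta$. The mean of $u$ on the unit sphere is
$$c_n\int_0^1\sigma(B(0,r))\,\frac{dr}{r^n}\ge c_1>0,$$
so $u(Z)\ge c_1$ for some $Z$ with $|Z|=1$. Take $\delta=\min(c_1/2,\rho^{N\gamma})$. In particular $Z\in\Omega$.

The functions $u_\pm=\max(\pm u-\delta,0)$ are continuous and subharmonic in $B(0,R)$; for $u_-$ this holds because it is harmonic wherever it is positive. They vanish at $0$, and $u_+u_-=0$. By \cite{ACF},
$$J(r)=\prod_\pm\frac1{r^2}\int_{B(0,r)}\frac{|\nabla u_\pm(X)|^2}{|X|^{n-1}}\,dX$$
is nondecreasing, and
$$J(R/2)\lesssim R^{-4}\prod_\pm\sup_{B(0,R)}u_\pm^2\lesssim R^{4(\gamma-1)}.$$
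If $u\le-2\delta$ somewhere in $B(0,L)$, then both $u_\pm$ reach the value $\delta$ in this ball. H\"older continuity and Poincar\'e's inequality then give $J(2L)\ge c(\delta)>0$, which is impossible for $R$ large. Hence $v=u+2\delta$ is positive in $B(0,L)$.

Let $v_0$ solve the Dirichlet problem in the interior of $B(0,L)\setminus E$, with data $0$ on $E$ and $v$ on the rest of the sphere. Then $v_0\geq0$ and $v-3\delta\le v_0\le v$, so $v_0(Z)\ge c_1/2$. Since $\dim E<n$, this open set is connected, and thus $v_0>0$. By (H3),
$$G(X)\lesssim G(Z)\,v_0(X)\lesssim G(Z)\,(|X|^\gamma+\delta)\quad\mbox{for }|X|\le1.$$
Therefore $\sup_{B(0,\rho^N)}G\lesssim\rho^{N\gamma}\sup_{B(0,1)}G$, and (H1) gives the claim.
\end{proof}

\subsection{Harmonic measure in terms of the potential}

\begin{lemma}\label{lemba}
For some $\ve_0>0$ we have $b_j^2\lesssim(T_{\ve_0}^\sigma a^2)_j$.
\end{lemma}

\begin{proof}
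Let $j\ge1$, $Q=Q_j^t(x)$, and let $Q'$ be a child of $Q$. Put $\beta=\alpha/2$ and take $\eta$ from Lemma \ref{lemacf}. Let $i_0$ be the largest $i\in[1,j]$ such that $\osc_{E\cap B(x,r_i)}U>\eta\,r_i^\gamma$, or $i_0=0$ if there is none. By \eqref{oscbig} and Lemma \ref{lemacf},
\begin{equation}\label{stop}
a_{i_0-q}(x)\gtrsim1,\qquad\Theta_j(x)\lesssim\rho^{-\beta(j-i)}\Theta_i(x)\quad(i_0\le i\le j).
\end{equation}

\smallskip
\emph{The test function.} For small $\tau>0$ and $P\in\{Q,Q'\}$, let $\phi_P$ be smooth, with $0\le\phi_P\le1$ and $|\nabla\phi_P|\lesssim1/\tau$, equal to $1$ on $P$ and to $0$ at distance $\ge\tau$ from $P$. Let $h=\phi_{Q'}-c_\tau\phi_Q$, with $c_\tau$ such that $\int h\,d\omega=0$. By \eqref{thin}, as $\tau\to0$ we have $c_\tau\to\omega(Q')/\omega(Q)$ and
\begin{equation}\label{limit}
\int h\,d\sigma\to\sigma(Q')\,(1-k_{Q'}/k_Q).
\end{equation}
All the estimates below are uniform in $\tau$.

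Let $d(y)=\min\big(r_j,\dist(y,E\setminus Q_{j+1}^t(y))\big)$. For $y,z\in E$ we have $|h(z)-h(y)|\lesssim|z-y|/d(y)$. Indeed, either $d(y)\le2\tau$, or $h$ is constant on $E\cap B(y,d(y)/2)$. Using (H2) with the radius $(|X-y|\,d(y))^{1/2}$, we deduce
\begin{equation}\label{near}
|Hh(X)-h(y)|\lesssim\min\big(1,|X-y|/d(y)\big)^\beta.
\end{equation}
Also, Lemma \ref{lemdecay} and \eqref{stop} give
\begin{equation}\label{far}
|Hh(X)|\lesssim\Big(\frac{r_j}{|X-x|}\Big)^{s+\beta}\quad\mbox{for }|X-x|\lesssim r_{i_0}.
\end{equation}

\smallskip
\emph{A representation formula.} Let $\chi$ be a standard cutoff, equal to $1$ on $B(x,Cr_{i_0})\supset\supp h$ and supported in the double ball. The function $V=\chi\,(U-U(x))$ satisfies $-\Delta V=\chi\sigma+W$, where $W$ is a function supported in $\{|X-x|\approx r_{i_0}\}$. Since $\int_B|\nabla U|\lesssim r^{s+1}$ for all balls $B$ of radius $r$, we have $\|W\|_1\lesssim r_{i_0}^s$.

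For each $m$, take smooth functions $\theta_P$, $P\in\DD_m^1$, with sum $1$ on $E$, such that $\supp\theta_P\subset B(z_P,Cr_m)$ and $|\nabla^l\theta_P|\lesssim r_m^{-l}$ for $l\le2$. For $m\ge i_0$ and $P\in\DD_m^1$ put
$$g_P=\chi\,\theta_P\sum_{P'\in\DD^1_{m+1}}(U_{P'}-U_P)\,\theta_{P'},\qquad g_*=\chi\sum_{P'\in\DD_{i_0}^1}(U_{P'}-U(x))\,\theta_{P'}.$$
Then $V=g_*+\sum_{m\ge i_0}\sum_{P\in\DD_m^1}g_P$ uniformly on $E$, and
$$|\Delta g_*|\lesssim r_{i_0}^{\gamma-2},\qquad|\Delta g_P|\lesssim r_m^{\gamma-2}\inf_Pa_{m-q}.$$

Let $g$ be any of the functions $V$, $g_*$, $g_P$, $h$. Then $g-Hg$ is the Green potential in $\Omega$ of $-\Delta g$. The symmetry of the Green function and the identity $\int h\,d(\Delta g)=\int g\,\Delta h$ give
$$\int Hh\,d(\Delta g)=\int Hg\,\Delta h\,dX.$$
The right side depends only on $g|_E$, continuously in the uniform norm. Hence
\begin{equation}\label{repr}
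-\int h\,d\sigma=\int Hh\,(W+\Delta g_*)\,dX+\sum_{m\ge i_0}\sum_{P\in\DD_m^1}I_P,
\end{equation}
where $I_P=\int Hh\,\Delta g_P\,dX$.

\smallskip
\emph{The estimates.} By \eqref{far}, and since $s+\beta<n+1$,
\begin{equation}\label{ball}
r_m^{\gamma-2}\int_{B(x,Cr_m)}|Hh|\,dX\lesssim r_j^s\,\rho^{\beta(j-m)}\qquad(i_0\le m\le j).
\end{equation}
By \eqref{far}, \eqref{ball}, and \eqref{stop}, the first term on the right of \eqref{repr} has modulus $\lesssim r_j^s\rho^{\beta(j-i_0)}a_{i_0-q}(x)$. In the sum, only cubes with $|z_P-x|\lesssim r_{i_0}$ contribute. Fix a large constant $C_3$ and divide them into three families.

First, let $m<j$ and $|z_P-x|\le C_3r_m$. By \eqref{ball}, such cubes of generation $m$ contribute $\lesssim r_j^s\rho^{\beta(j-m)}A^\sigma_{m-q}a_{m-q}(x)$.

Second, let $m\ge j$ and $|z_P-x|\le C_3r_j$. Since $\int\Delta g_P=0$, we may subtract $h(y)$ from $Hh$ for any $y\in P$. Averaging in $y$ and using \eqref{near},
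$$|I_P|\lesssim\int_Pa_{m-q}(y)\,\min(1,r_m/d(y))^\beta\,d\sigma(y).$$
By Cauchy--Schwarz and \eqref{thin}, such cubes of generation $m$ contribute
$$\lesssim r_j^s\,\rho^{\beta'(m-j)}\big(A^\sigma_{j-q}a_{m-q}^2(x)\big)^{1/2},$$
for some $\beta'\in(0,\beta]$.

Third, let $|z_P-x|>C_3\max(r_m,r_j)$. Then $r_{i+1}<|z_P-x|\le r_i$ for some $0\le i\le\min(j,m)$. The function $h$ vanishes on $B(z_P,|z_P-x|/2)$, so (H2) and \eqref{far} give $|Hh|\lesssim\rho^{\alpha(m-i)}\rho^{(s+\beta)(j-i)}$ on $\supp g_P$. For fixed $i$ and $m$, these cubes contribute
$$\lesssim r_j^s\,\rho^{\beta(j-i)}\rho^{\alpha(m-i)}A^\sigma_{i-q}a_{m-q}(x).$$

We add these bounds, apply Cauchy--Schwarz, and use \eqref{limit}. This proves the lemma with $\ve_0=\beta'$.
\end{proof}

\subsection{Changing the measure}

Choose $\ve\in(0,\gamma)$ so that Lemmas \ref{lemab} and \ref{lemba} hold with $\ve_0=2\ve$, and write $T^\mu=T_\ve^\mu$ from now on. By \eqref{compose},
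\begin{equation}\label{two}
T^\omega a^2\lesssim T^\omega b^2,\qquad T^\sigma b^2\lesssim T^\sigma a^2.
\end{equation}
Let $\{\mu,\nu\}=\{\sigma,\omega\}$ and $f\in\{a^2,b^2\}$. We claim that, for every $\eta>0$,
\begin{equation}\label{transfer}
T^\mu f\le C_\eta\,T^\nu f+\eta\,T^\mu b^2.
\end{equation}
Fix $x$ and $m\ge i$. Take a cube $R\supset E\cap B(x,r_i)$ of generation $i-q$ and the martingale $X_m$ of \eqref{entropy}. For small $\lambda>0$, Chebyshev's inequality gives
$$\frac{\mu(\{y\in R:X_m(y)<\lambda\})}{\mu(R)}\lesssim\frac1{\log(1/\lambda)}\sum_{l=i-q}^mA^\mu_{i-q}b_l^2(x).$$
If a cube $P$ of generation $m$, from any lattice, meets $\{X_m\ge\lambda\}$, then $\mu(P)/\mu(R)\lesssim\lambda^{-1}\nu(P)/\nu(R)$ by doubling. As $f$ is bounded, we get
$$A_i^\mu f_m\lesssim\frac1\lambda\,A^\nu_{i-q}f_m+\frac1{\log(1/\lambda)}\sum_{l=i-q}^mA^\mu_{i-q}b_l^2.$$
Summing with the weights that define $T^\mu$, and taking $\lambda$ small, proves \eqref{transfer}.

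All the quantities in \eqref{transfer} are finite. So the choice $f=b^2$ gives $T^\sigma b^2\approx T^\omega b^2$. The choice $f=a^2$, $\mu=\sigma$, together with \eqref{two}, gives $T^\sigma a^2\lesssim T^\omega a^2$. Thus
$$T^\sigma a^2\lesssim T^\omega a^2\lesssim T^\omega b^2\approx T^\sigma b^2\lesssim T^\sigma a^2,$$
and the Main Lemma is proved. \qed

\section{The AD regular case}

\subsection{From coefficients to square functions}

Let
$$e_j(x)=r_j^{-2\gamma}\fint_{B(x,r_j)}|U(x)-U(y)|^2\,d\sigma(y)\lesssim1.$$
By Fubini,
\begin{equation}\label{Me}
1+\MM(x,r_N)\approx1+\sum_{j\le N}e_j(x).
\end{equation}
The set $E\cap B(x,r_j)$ lies in a cube $R$ of generation $j-q$, and $|U(y)-U_R|\lesssim\sum_{m\ge j-q}r_m^\gamma a_m(y)$ for $y\in R$ by telescoping. This gives the second of the following estimates, and the first is immediate:
\begin{equation}\label{ae}
a_j^2\lesssim e_{j-q}\quad(j\ge1),\qquad e_j\lesssim(T^\sigma a^2)_j+\sum_{m\ge j-q}\rho^{\gamma(m-j)}a_m^2.
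\end{equation}

For $Y_N\ge0$, write $Z_N\asymp Y_N$ at $x$ if $C^{-1}Y_N-C(x)\le Z_N\le CY_N+C(x)$ for all $N$, with $C=C(n,s,C_0)$ and $C(x)<\infty$.

We will use the following fact \cite[Chapter VII]{Neveu}. If a martingale $M_N$ has bounded increments and $V_N$ is the sum of their conditional variances, then almost surely $|M_N|\le\eta V_N+C(x,\eta)$ for all $N$ and all $\eta>0$. Applying this $p$ times, we see that a bounded nonnegative adapted sequence $g_i$ satisfies, almost surely,
\begin{equation}\label{levy}
\sum_{i\le N}\E_{i-p}\,g_i\le(1+\eta)\sum_{i\le N}g_i+C(x,\eta,p).
\end{equation}

\begin{lemma}\label{lemsum}
Let $\mu\in\{\sigma,\omega\}$ and $f\in\{a^2,b^2\}$. Then $\sum_{j\le N}(T^\mu f)_j\asymp\sum_{j\le N}f_j$ at $\mu$-a.e. point.
\end{lemma}

\begin{proof}
Only the upper bound needs proof. Let $\E_i^t$ be the conditional expectation on $\DD_i^t$ with respect to $\mu$, and set
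$$f_m^t(y)=\inf_{Q^t_{m+q}(y)}f_m,\qquad g_i^t=\sum_{m\ge i}\rho^{\ve(m-i)}\,\E^t_{i+q}f_m^t,$$
with the same $q$ in both formulas. Every cube $P$ of generation $m$, from any lattice, contains a cube of $\DD^t_{m+q}$ of comparable measure. Hence $\int_{B(x,r_i)}f_m\,d\mu\lesssim\int_{B(x,Cr_i)}f_m^t\,d\mu$ for all $t$ and $m\ge i$. The set $E\cap B(x,Cr_i)$ lies in $Q^t_{i-q}(x)$ for some $t$, and so
$$\sum_{j\le N}(T^\mu f)_j\lesssim\sum_t\sum_{i\le N}\E^t_{i-q}\,g_i^t.$$
By \eqref{levy} it suffices to bound $\sum_{i\le N}g_i^t$. Since $g_i^t=f_i^t+\rho^\ve\,\E^t_{i+q}g^t_{i+1}$, another use of \eqref{levy} gives
$$\sum_{i\le N}g_i^t\le\sum_{i\le N}f_i+\rho^\ve(1+\eta)\sum_{i\le N}g_i^t+C(x).$$
We conclude by taking $\eta$ with $\rho^\ve(1+\eta)<1$.
\end{proof}

\subsection{Proof of Theorem \ref{teo2}}

By \eqref{Me}, \eqref{ae}, Lemma \ref{lemsum}, and the Main Lemma,
$$\MM(x,r_N)\asymp\sum_{j\le N}a_j(x)^2\asymp\sum_{j\le N}b_j(x)^2$$
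both $\sigma$-a.e. and $\omega$-a.e. Take $R=E$ and the martingale $X_m$ of \eqref{entropy} for the lattice $\DD^t$. For $j\ge1$, the increment $-\log(X_{j+1}/X_j)$ is bounded, with conditional mean $\approx b(Q_j^t)^2$ and conditional variance $\lesssim b(Q_j^t)^2$. Therefore $-\log X_N\asymp\sum_{j\le N}b(Q_j^t)^2$ at $\mu$-a.e. point. Now $X_N\approx\Theta_N$ if $\mu=\sigma$, and $X_N\approx1/\Theta_N$ if $\mu=\omega$. Summing over $t$, we obtain
$$-\log\Theta_N(x)\asymp\MM(x,r_N)\quad\mbox{$\sigma$-a.e.},\qquad\log\Theta_N(x)\asymp\MM(x,r_N)\quad\mbox{$\omega$-a.e.}$$
These contain the two pointwise estimates of the theorem. They also show that $\Theta_N$ stays bounded away from $0$ and $\infty$ at $(\sigma+\omega)$-a.e. point of $E_0$. On $E\setminus E_0$, it tends to $0$ at $\sigma$-a.e. point and to $\infty$ at $\omega$-a.e. point. The assertions on absolute continuity and singularity follow by differentiation of measures. Finally, $\dim\omega$ is the essential supremum of the lower local dimension of $\omega$, that is,
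$$s-\dim\omega=\essinf_x\ \limsup_{N\to\infty}\frac{\log\Theta_N(x)}{\log(1/r_N)}.$$
This gives \eqref{eqdim}. \qed

\subsection{Proof of (a)$\,\Leftrightarrow\,$(b) in Theorem \ref{teo3}}

Call a bounded sequence $f$ Carleson if $\sum_{m\ge i}A_i^\sigma f_m(x)$ is bounded uniformly in $i$ and $x$. If $f$ is Carleson, then so is $T^\sigma f$. Indeed, in $\sum_{j\ge i_1}A^\sigma_{i_1}(T^\sigma f)_j$ the terms with $i<i_1$ have summable weights, and the others add up to at most $C\sum_{m\ge i_1}A^\sigma_{i_1-1}f_m$.

By Fubini, (b) means that $(e_j)$ is Carleson. By \eqref{ae}, this holds if and only if $a^2$ is Carleson, and by the Main Lemma, if and only if $b^2$ is Carleson. By \eqref{entropy} with $\mu=\sigma$, the last condition says that
\begin{equation}\label{hr}
-\fint_R\log X_m\,d\sigma\le C\quad\mbox{for all cubes $R$ and all $m$.}
\end{equation}
We recall why this is equivalent to (a); compare \cite{Buckley}, \cite{FKP}. If $\omega\in A_\infty(\sigma)$, the bound $\omega(\{X_m<\lambda\})\le\lambda\,\omega(R)$ implies $\sigma(\{X_m<\lambda\})\le C\lambda^c\sigma(R)$, and \eqref{hr} follows. Conversely, let $F\subset R$ be a union of cubes of generation $m$. Jensen's inequality on $F$ and on $R\setminus F$ turns \eqref{hr} into
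$$\frac{\sigma(F)}{\sigma(R)}\,\log\frac{\omega(R)}{\omega(F)}\le C+\log2.$$
By approximation this holds for all Borel sets $F\subset R$. As both measures are doubling and every ball lies in a cube of comparable size, this is the $A_\infty$ condition. \qed

\section{Extension to arbitrary domains}

In this section the constants may depend on the growth and lower density constants of the measures involved.

\subsection{Changing the density}

Let $\lambda$ be a finite measure with compact support, and let $F$ be a Borel set such that
\begin{equation}\label{growthF}
\lambda(B(x,r))\le C\,r^s\quad\mbox{for all $x\in F$ and $r>0$.}
\end{equation}
Translate the standard dyadic grid of $\R^{n+1}$ by a vector $w$, uniformly distributed in $[0,1]^{n+1}$. Let $\E_l$, $l\ge0$, be the conditional expectation with respect to $\lambda$ on the cubes of side $2^{-l}$. Given $x\ne y$, define $j=j(x,y)$ by $2^{-j-1}<|x-y|\le2^{-j}$. Following \cite{NTV}, call $(x,y)$ \emph{good} if, for each $0\le l\le j-J$, the ball $B(x,2^{1-(j+l)/2})$ lies in a single cube of side $2^{-l}$. The probability that this fails is at most $C2^{-J/2}$, and we fix $J=J(n)$ so that it is at most $1/4$.

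We assume that $\diam F\le2^{-J}$, which in our applications is achieved by scaling. For bounded $f$ and $x,y\in F$, put
$$\mathcal R f(x,y)=U^{f\lambda}(x)-U^{f\lambda}(y)-\E_{j-J}f(x)\,\big(U^\lambda(x)-U^\lambda(y)\big)$$
if $(x,y)$ is good, and $\mathcal Rf(x,y)=0$ otherwise.

\begin{lemma}\label{lempara}
For every $w$,
$$\iint_{F\times F}\frac{|\mathcal Rf(x,y)|^2}{|x-y|^{s+2\gamma}}\,d\lambda(x)\,d\lambda(y)\lesssim\|f\|_{L^2(\lambda)}^2.$$
\end{lemma}

\begin{proof}
Let $f_0=\E_0f$ and $f_l=\E_lf-\E_{l-1}f$ for $l\ge1$, and let $K(z)=\EE(x-z)-\EE(y-z)$. For a good pair,
$$\mathcal Rf(x,y)=\sum_{l>j-J}\int Kf_l\,d\lambda+\sum_{l\le j-J}\int K\,(f_l-f_l(x))\,d\lambda.$$
Let $P_rg=p_r*(|g|\lambda)$, where
$$p_r(z)=r^{-\gamma}|z|^{1-n}\min\big((r/|z|)^{\gamma/2},\,r/|z|\big).$$
By \eqref{growthF}, $p_r*\lambda\lesssim1$ on $F$, and $p_r*(\lambda|_F)\lesssim1$ everywhere. By Schur's test, $P_r$ is bounded from $L^2(\lambda)$ to $L^2(\lambda|_F)$, uniformly in $r$.

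Let $l>j-J$. The function $f_l$ has mean zero on each cube of side $2^{1-l}$, so on each such cube we may subtract a constant from $\EE(x-\cdot)$. On the cubes within distance $C2^{-l}$ of $x$ we subtract the value of $\EE$ at radius $2^{-l}$, and on the others the value at the center. Doing the same for $y$, we get
$$\Big|\int Kf_l\,d\lambda\Big|\lesssim2^{-j\gamma}\,2^{-(l-j)\gamma}\,\big(P_{2^{-l}}f_l(x)+P_{2^{-l}}f_l(y)\big).$$
Now let $l\le j-J$ and $r=2^{-(j+l)/2}$. By goodness, $f_l-f_l(x)$ vanishes on $B(x,2r)$. Outside this ball $|K(z)|\lesssim2^{-j}|x-z|^{-n}$. Hence
$$\Big|\int K\,(f_l-f_l(x))\,d\lambda\Big|\lesssim2^{-j\gamma}\,2^{-(j-l)(1-\gamma)/2}\,\big(P_rf_l(x)+|f_l(x)|\big).$$
On $\{(x,y)\in F\times F:j(x,y)=j\}$, both marginals of $|x-y|^{-s}d\lambda(x)d\lambda(y)$ are $\lesssim\lambda|_F$. So the integral in the lemma is bounded by a constant times
$$\sum_j\Big(\sum_l2^{-c|j-l|}\|f_l\|_{L^2(\lambda)}\Big)^2\lesssim\sum_l\|f_l\|^2_{L^2(\lambda)}=\|f\|_{L^2(\lambda)}^2.\qedhere$$
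\end{proof}

\begin{lemma}\label{lemdens}
Let $f$ be bounded and $\tau\le\lambda|_F$. For $\lambda$-a.e. $x\in F$ with $f(x)\ne0$, $\MM_\tau U^{f\lambda}(x)$ is finite if and only if $\MM_\tau U^\lambda(x)$ is finite.
\end{lemma}

\begin{proof}
Let $\mathcal R^*(x,y)^2$ be the mean of $|\mathcal Rf(x,y)|^2$ in $w$. By Lemma \ref{lempara},
$$\int\frac{\mathcal R^*(x,y)^2}{|x-y|^{s+2\gamma}}\,d\tau(y)<\infty\quad\mbox{for $\lambda$-a.e. $x\in F$.}$$
Also, for a.e. $x$ we have $\E_lf(x)\to f(x)$ for a.e. $w$. So if $f(x)\ne0$ and $y$ is close enough to $x$, then with probability at least $1/2$ the pair $(x,y)$ is good and $|\E_{j-J}f(x)-f(x)|\le|f(x)|/2$. For some such $w$ we have $|\mathcal Rf(x,y)|\le2\mathcal R^*(x,y)$. Thus each of the numbers $|U^{f\lambda}(x)-U^{f\lambda}(y)|$ and $|f(x)|\,|U^\lambda(x)-U^\lambda(y)|$ is at most twice the other plus $4\mathcal R^*(x,y)$. The remaining points $y$ are harmless, because both potentials are bounded on $F$.
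\end{proof}

\begin{proof}[Proof of \textup{(b)}$\,\Leftrightarrow\,$\textup{(c)} in Theorem \ref{teo3}]
Assume (b), and take $\lambda=\sigma$ and $F=E$ above. For a good pair, the cube defining $\E_{j-J}f(x)$ contains $B(x,2^{-j})$, and so $|\E_{j-J}f(x)|\lesssim\fint_{B(x,C|x-y|)}|f|\,d\sigma$. Averaging Lemma \ref{lempara} in $w$, we find that $\int\MM_\sigma U^{f\sigma}d\sigma$ is at most a constant times
$$\|f\|^2_{L^2(\sigma)}+\iint\Big(\fint_{B(x,C|x-y|)}|f|\,d\sigma\Big)^2\,\frac{|U^\sigma(x)-U^\sigma(y)|^2}{|x-y|^{s+2\gamma}}\,d\sigma(x)\,d\sigma(y).$$
Carleson's embedding theorem now gives (c). Conversely, for a ball $B$ of radius $r$, apply (c) to $f=1_{2B}$. The potential of $\sigma|_{E\setminus2B}$ has Lipschitz constant $\lesssim r^{\gamma-1}$ on $B$, and (b) follows since $\gamma<1$.
\end{proof}

\subsection{Proof of Theorem \ref{teo1}(a)}

Let $B$ be an open ball whose closure does not contain the pole, and let $\lambda=\omega|_B$. The Green function, extended by zero and regularized, is subharmonic in $B$ with Riesz measure $\lambda$, and it vanishes on $\partial\Omega$ outside a polar set. So $U^\lambda$ agrees with a harmonic function in $B$ on $\partial\Omega\cap B$, outside a polar set. Polar sets have zero harmonic measure.

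By differentiation of measures and the upper density theorem for $\HH^s$, at $\omega$-a.e. $x\in E$ the density $k=d\omega|_E/d\HH^s|_E$ is positive and finite, and $\limsup_{r\to0}r^{-s}\omega(B(x,r))<\infty$. Hence $\omega$-almost all of $E\cap B$ is covered by countably many compact sets $F\subset E\cap B$, with $\diam F\le2^{-J}$, on each of which \eqref{growthF} holds, $k$ is bounded above and below, and $U^\lambda$ is Lipschitz.

Fix such an $F$. Let $f=1_F/k$, so that $\mu=f\lambda=\HH^s|_F$. This measure satisfies \eqref{growth}. For good pairs in $F\times F$,
$$|U^\mu(x)-U^\mu(y)|\le C\,|x-y|+|\mathcal Rf(x,y)|.$$
Each pair is good with probability at least $3/4$. Averaging in $w$, and using Lemma \ref{lempara} and $\gamma<1$, we get $\int\MM_\mu U^\mu\,d\mu<\infty$. So $F$ is balanced. Countably many balls $B$ cover $E$, and the proof is complete. \qed

\subsection{Proof of Theorem \ref{teo1}(b)}

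Let $F$ be balanced, with $\diam F\le1$, and let $\mu=\HH^s|_F$. Let $F_1\subset F$ be a nonempty compact set such that
\begin{equation}\label{F1}
\mu(B(x,r))\ge c\,r^s\quad\mbox{for $x\in F_1$ and $0<r\le1$.}
\end{equation}

\begin{lemma}\label{lemsuper}
The set $F_1$ is contained in a compact $s$-AD regular set.
\end{lemma}

\begin{proof}
Take a dyadic lattice on $F_1$ satisfying \eqref{fat}; its existence only requires the metric doubling property \cite{HK}. If $Q_i\subset Q$ are disjoint cubes, then the balls $B(z_{Q_i},c\,\ell(Q_i)/3)$ are disjoint. So \eqref{F1} and \eqref{growth} give
\begin{equation}\label{pack}
\sum_i\ell(Q_i)^s\lesssim\ell(Q)^s.
\end{equation}
In particular, the $\eta r$-neighborhood of $F_1\cap B(x,r)$ has volume $\lesssim\eta^{n+1-s}r^{n+1}$. Thus for each $Q$ there is a ball $B_Q\subset B(z_Q,\ell(Q))$ whose radius and distance to $F_1$ are $\approx\ell(Q)$. Let $\nu_Q$ be a rescaled copy of a fixed $s$-AD regular measure, supported in $B_Q$, with diameter $\approx\ell(Q)$ and mass $\ell(Q)^s$.

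Fix $N$. We mark cubes inductively, from generation $N$ up to generation $0$. The cube $Q$ is marked if the sum of $\ell(P)^s$ over its marked proper descendants is less than $\ell(Q)^s$. Let $m(Q)$ be the sum of $\ell(P)^s$ over all marked $P\subset Q$. Then $m(Q)\ge\ell(Q)^s$ in generations $\le N$, and $m(Q)\le2\ell(Q)^s$ if $Q$ is marked. Applying \eqref{pack} to the maximal marked cubes in $Q$, we get $m(Q)\lesssim\ell(Q)^s$ for all $Q$.

Let $\nu^N$ be the sum of the measures $\nu_Q$ over the marked cubes, and consider a ball $B(x,r)$ with $r\le1$. The balls $B_Q$ with $\ell(Q)\gg r$ which meet it have $\ell(Q)\approx\dist(x,F_1)$, so their number is bounded. The other ones come from descendants of boundedly many cubes of side $\approx r$. Hence $\nu^N(B(x,r))\lesssim r^s$. If $x\in\supp\nu_Q$ with $Q$ marked, the reverse inequality also holds: use $\nu_Q$ when $r\lesssim\ell(Q)$, and the lower bound for $m$ on an ancestor of $Q$ otherwise. Likewise $\nu^N(B(x,r))\gtrsim r^s$ when $x\in F_1$ and $r\ge Cr_N$. So any weak limit of the $\nu^N$ is an $s$-AD regular measure whose support contains $F_1$.
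\end{proof}

\begin{lemma}\label{lemext}
Let $E\supset F_1$ be $s$-AD regular and $\sigma=\HH^s|_E$. Then $\MM_\sigma U^\sigma<\infty$ at $\HH^s$-a.e. point of $F_1$.
\end{lemma}

\begin{proof}
We first show that $\int_{F_1}\MM_\sigma u\,d\sigma<\infty$ for $u=U^\mu$. For $y\in E$ and $m\ge0$, let
$$c_m(y)^2=2^{m(2s+2\gamma)}\iint_{B(y,2^{1-m})^2}|u(z)-u(z')|^2\,d\mu(z)\,d\mu(z').$$
By Fubini, $\sum_m\int c_m^2\,d\sigma\lesssim\int\MM_\mu u\,d\mu<\infty$. Let $d(y)=\dist(y,F_1)$. If $2^{-m}\ge2d(y)$, then $\mu(B(y,2^{-m}))\gtrsim2^{-ms}$, and we let $u_m(y)$ be the $\mu$-mean of $u$ on this ball. For $2^{-j}\ge2d(y)$, telescoping down to the scale $d(y)$ and the H\"older continuity of $u$ give
$$|u(y)-u_j(y)|\lesssim\sum_{m\ge j}2^{-m\gamma}c_m(y)+d(y)^\gamma.$$
If $x\in F_1$, $y\in E$, and $2^{-j-2}<|x-y|\le2^{-j-1}$, this applies to both $x$ and $y$. Moreover $|u_j(x)-u_j(y)|\lesssim2^{-j\gamma}c_j(y)$. Therefore
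$$\int_{F_1}\MM_\sigma u\,d\sigma\lesssim1+\sum_m\int c_m^2\,d\sigma+\int\sum_{j\ge0:\,2^{-j}\ge2d(y)}\big(2^jd(y)\big)^{2\gamma}\,d\sigma(y)<\infty.$$
Now we apply Lemma \ref{lemdens} on the set $E\cup F$, with $\lambda=\HH^s|_{E\cup F}$ and $\tau=\sigma$. The choice $f=1_F$ shows that $\MM_\sigma U^\lambda<\infty$ a.e. on $F_1$. The choice $f=1_E$ then gives the lemma.
\end{proof}

By \eqref{lowdens} we can choose $F_1$ satisfying \eqref{F1} with $\HH^s(F\setminus F_1)<\ve/2$. Take $E$ from Lemma \ref{lemsuper} and let $\Omega=\R^{n+1}\setminus E$. By Lemma \ref{lemext} there is a compact set $F'\subset F_1\cap E_0$ with $\HH^s(F\setminus F')<\ve$. Theorem \ref{teo2} completes the proof of Theorem \ref{teo1}(b). \qed

\section{Homogeneous Cantor sets}

We now prove Theorem \ref{teo4}. The idea of comparing potentials on identical pieces of a Cantor set goes back to \cite{MV} and \cite{Volberg}. Assume $\diam E=1$. It suffices to find $\eta>0$ such that
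\begin{equation}\label{unbal}
\osc_{E\cap B(x,r)}U^\sigma\ge\eta\,r^\gamma\quad\mbox{for all $x\in E$ and $0<r\le1$.}
\end{equation}
Indeed, by \eqref{oscbig}, \eqref{Me}, and \eqref{ae}, we then have $1+\MM(x,r)\gtrsim\log(1/r)$ everywhere on $E$. So $\dim\omega<s$ by \eqref{eqdim}. Also, every Borel subset of $E$ satisfies \eqref{lowdens}, so Lemma \ref{lemext} shows that $E$ has no balanced subset of positive measure. The second assertion then follows from Theorem \ref{teo1}(a).

Suppose that \eqref{unbal} fails for balls $B(x_k,r_k)$ and constants $\eta_k\to0$. Rescale these balls to $B(0,R_k)$, where $R_k\to\infty$ and $\eta_kR_k^\gamma\to0$. Along a subsequence, the rescaled versions of $\sigma$ and of $U^\sigma(x_k)-U^\sigma$ converge to an $s$-AD regular measure $\mu$, with unbounded support $F\ni0$, and to a $\gamma$-H\"older function $u$ such that
$$\Delta u=\mu,\qquad u=0\ \mbox{ on }F.$$
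For every $r\in2^{\mathbb Z}$, the set $F$ splits into pieces of diameter at most $r$, at mutual distances at least $r/C_1$, such that the restrictions of $\mu$ to the pieces are translates of one another. All these properties survive further dyadic blow-ups.

We may assume that one of the following holds:
\begin{itemize}
\item[(i)] no nonzero harmonic function in an open ball $B$ centered on $F$ vanishes on $F\cap B$;
\item[(ii)] $F$ lies in a hyperplane $\Pi$.
\end{itemize}
For if (i) fails, take a derivative of maximal order of such a function which vanishes on all of $F\cap B$. Its gradient is nonzero at some point of $F\cap B$. Near that point $F$ lies in a smooth hypersurface, and a blow-up there leads to (ii). In case (ii), $u$ is even with respect to $\Pi$, because its odd part is harmonic and has sublinear growth.

Let $r$ be small. By AD regularity there are two distinct pieces $Q$ and $Q+z$ of scale $r$, with $|z|\lesssim r$. The function $v=u(\cdot+z)-u$ vanishes on $Q$ and is harmonic near $Q$. In case (i), $v$ vanishes in a ball. In case (ii), the restriction of $v$ to $\Pi$ is real analytic near $Q$ and vanishes on a set of dimension $s>n-1$, so it vanishes on an open part of $\Pi$. Its normal derivative vanishes there too, by evenness, and again $v$ vanishes in a ball.

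The complement of $F\cup(F-z)$ is connected, since $s<n$. So $v\equiv0$, and thus $F+z=F$. If $r$ is so small that $|z|<1/C_1$, then all the points $0,z,2z,\ldots$ lie in the same piece of scale $1$. This is impossible, because that piece is bounded. \qed

\end{document}
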